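\documentclass[12pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
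\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\arxiv}[1]{\href{http://arxiv.org/abs/#1}{{\tt arXiv:#1}}}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ec}{ec}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\title[Noetherianity in degree at most three]{Noetherianity for algebraic representations of degree at most three}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

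\begin{abstract}
Eggermont and Snowden proved that algebraic representations of infinite rank classical groups are topologically noetherian, and asked if noetherianity holds for ideals and modules. We show that it does for all representations of degree at most three in characteristic~0, and that it fails in degree two in every positive characteristic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $\bk$ be an algebraically closed field, and let $\bG$ be one of the groups $\GL=\bigcup \GL_n(\bk)$, $\bO=\bigcup \bO_n(\bk)$, or $\Sp=\bigcup \Sp_{2n}(\bk)$. Write $\bV=\bigcup \bk^n$ for the standard representation and $\bV_*=\bigcup (\bk^n)^*$ for its restricted dual. A representation of $\bG$ is {\bf algebraic of degree $\le d$} if it is a subquotient of a finite direct sum of representations $\bV^{\otimes n} \otimes \bV_*^{\otimes m}$ with $n+m \le d$. A representation of $\GL$ is {\bf polynomial} if one can take $m=0$ throughout. The following theorem was proved by Draisma \cite{draisma} for polynomial representations, and by Eggermont and Snowden \cite{es} in general.

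\begin{theorem}[Draisma, Eggermont--Snowden] \label{thm:es}
If $\bE$ is an algebraic representation of $\bG$ then the $\bG$-stable radical ideals of $\Sym(\bE)$ satisfy the ascending chain condition.
\end{theorem}

There are now several stronger topological statements in characteristic~0: Snowden \cite{spectrum} treats the spectrum of equivariant primes for polynomial representations, and Danelon \cite{danelon} treats infinite powers of algebraic representations. The basic question, raised in \cite[\S 1.3]{es}, is whether the word ``radical'' can be deleted. More generally, is $\Sym(\bE) \otimes \bE'$ a {\bf $\bG$-noetherian} module for every algebraic $\bE'$, in the sense that its $\bG$-stable submodules satisfy the ascending chain condition?

Little is known about this, even for polynomial representations. The answer is yes in degree one \cite{cohen, delta}. In characteristic~0 it is yes for a few individual representations of degree two, such as $\Sym^2(\bV)$ and $\Lambda^2(\bV)$ \cite{nss} and $\bV \oplus \Lambda^2(\bV)$ \cite{ss-sp}, and for some skew-commutative analogs \cite{nss2}. To our knowledge, the question has remained open for a pair of quadratic forms (see \cite{eggermont}) and for every representation of degree three; see \cite{cds} for a recent statement of the problem. In positive characteristic, Ganapathy has found counterexamples: $\Lambda^2(\bV)$ in characteristic~2 \cite{ganapathy}, and an algebra with generators of degrees up to $p$ in characteristic~$p$ \cite{ganapathy2}.

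\subsection{The main theorem}

We answer the question for all representations of degree at most three.

\begin{theorem} \label{thm:main}
Suppose $\bk$ has characteristic~$0$. Let $\bG \in \{\bO, \Sp, \GL\}$, let $\bE$ be an algebraic representation of $\bG$ of degree $\le 3$, and let $\bE'$ be an algebraic representation of any degree. Then $\Sym(\bE) \otimes \bE'$ is $\bG$-noetherian.
\end{theorem}

For example, the theorem applies to tuples of matrices under conjugation, and to tuples of cubic forms or tensors of order three. We deduce it from a more precise result about polynomial representations. The {\bf rank} of a partition $\lambda$ is the side length of the largest square in its Young diagram.

\begin{theorem} \label{thm:poly}
Suppose $\bk$ has characteristic~$0$. Let $\bE$ and $\bE'$ be polynomial representations, with $\bE$ of degree $\le 3$, and let $M$ be an equivariant quotient module of $\Sym(\bE) \otimes \bE'$. Then $M$ is $\GL$-noetherian. Moreover, each $\Tor_j^{\Sym(\bE)}(M, \bk)$ has finite length, and there is a constant $c$, independent of $j$, such that the partitions appearing in it have rank at most $c(\sqrt{j}+1)$.
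\end{theorem}

The order $\sqrt{j}$ is optimal, as one sees by taking $\bE=\Sym^2(\bV)$ and $M=\bk$. The theorem shows, for instance, that the ideal of the variety of $n \times n \times n$ tensors of slice rank $\le r$ is generated in degrees bounded independently of $n$, and that the same holds for its $j$th syzygies and for cubic forms. For order three and characteristic~0, this settles a question left open in \cite{bdd}.

The hypothesis on the characteristic cannot be weakened at all: in \S \ref{s:counter}, we show that Theorem~\ref{thm:main} fails for $\bE=\bV \otimes \bV$ in every positive characteristic.

As in \cite{nss}, we prove noetherianity by bounding $\Tor$, and we treat torsion and torsion-free modules separately. The torsion modules of \cite{nss} are controlled by finite dimensional algebra, but ours are not. Instead, we use the fact that a cubic tensor satisfying a nontrivial equivariant system of equations vanishes on a subspace of bounded codimension, which is also the basis of \cite{des}. We make this subspace unique on a suitable open set, and push forward from the Grassmannian in the manner of Kempf and Weyman \cite{weyman}. Following \cite{spectrum}, we work with super vector spaces so that points detect nilpotence. The Grassmannian has infinite dimension, and so each $\Tor$ group could a priori receive infinitely many contributions. The bound $c(\sqrt{j}+1)$ prevents this, and is preserved by the pushforward, which is what makes an induction possible.

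\subsection{Possible generalizations}

One would like to prove Theorem~\ref{thm:main} with no restriction on the degree of $\bE$. We have not been able to prove or disprove this, and so in degree $\ge 4$ we do not improve on Theorem~\ref{thm:es}. The only essential use of the restriction is in Lemma~\ref{lem:slice}. That lemma is false in degree four: squares of quadratic forms satisfy nontrivial equations, but do not vanish on subspaces of bounded codimension. To extend the argument one would need a version of Lemma~\ref{lem:grass} for parameter spaces of forms of higher degree, and these spaces are not homogeneous under $\GL$.

\subsection{Outline}

In \S \ref{s:red}, we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:poly}. In \S \ref{s:prelim}, we collect what we need about polynomial functors and Grassmannians. Theorem~\ref{thm:poly} is proved in \S \ref{s:main}, and the counterexample is given in \S \ref{s:counter}.

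\section{Reduction to the polynomial case} \label{s:red}

We assume that $\bk$ has characteristic~0 until \S \ref{s:counter}. The arguments in this section are module versions of those in \cite{es}; see also \cite[\S 3]{nss}.

\begin{lemma} \label{lem:red}
Assume Theorem~\ref{thm:poly}. If $\bE$ and $\bE'$ are polynomial representations, with $\bE$ of degree $\le 3$, then $M=\Sym(\bE) \otimes \bE'$ is $\bO$-noetherian.
\end{lemma}

\begin{proof}
Put $M^+=\Sym(\Sym^2(\bV) \oplus \bE) \otimes \bE'$, which is $\GL$-noetherian by Theorem~\ref{thm:poly}. Regard an element $y$ of $M^+$ as an $M$-valued polynomial function of a symmetric form $\gamma$ on $\bV$, so that $(gy)(\gamma)=g \cdot y(g^*\gamma)$. Let $\beta$ be the standard form. For an $\bO$-stable submodule $N$ of $M$, let
\begin{displaymath}
N^+=\{ y \in M^+ \mid \text{$(gy)(\beta) \in N$ for all $g \in \GL$} \}.
\end{displaymath}
This is a $\GL$-stable submodule of $M^+$, and $N \mapsto N^+$ preserves inclusions. It is thus enough to show that every $x \in N$ has the form $y(\beta)$ with $y \in N^+$.

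Suppose $x$ involves only the first $n$ basis vectors, and let $N_0$ be the $\bO_n$-representation it generates. The nondegenerate forms on $\bk^n$ make up an affine variety that is homogeneous under $\GL_n$. It carries a homogeneous vector bundle whose fiber at $h^*\beta$ is $h^{-1}N_0$, for $h \in \GL_n$. Choose a section $y$ with $y(\beta)=x$. After multiplying by a power of the discriminant, we have $y \in M^+$. Now let $g \in \GL_m$, with $m \ge n$, and suppose the restriction of $g^*\beta$ to $\bk^n$ is nondegenerate, say equal to $h^*\beta$. By Witt's theorem, $gh^{-1} \colon \bk^n \to \bk^m$ extends to an element $o$ of $\bO_m$. Thus $(gy)(\beta) \in oN_0 \subset N$. Such $g$ are dense in $\GL_m$, and so $y \in N^+$.
\end{proof}

\begin{proposition}
Theorem~\ref{thm:poly} implies Theorem~\ref{thm:main}.
\end{proposition}

\begin{proof}
First let $\bG=\bO$. Noetherianity passes to quotients of $\bE$ and to subquotients of $\bE'$. It also passes from a representation $\bF$ to a subrepresentation $\bE$: since $\Sym(\bF)$ is faithfully flat over $\Sym(\bE)$, extension of scalars is injective on submodules. The result therefore follows from Lemma~\ref{lem:red}. Next, restriction along $\bO \subset \GL$ takes both $\bV$ and $\bV_*$ to $\bV$. It thus preserves algebraic representations of degree $\le d$, and so the theorem for $\bO$ gives the theorem for $\GL$. In the same way, the theorem for $\GL$ gives the theorem for $\Sp$, by means of the homomorphism $\GL \to \Sp$ defined by the symplectic form on $\bV \oplus \bV_*$.
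\end{proof}

\section{Preliminaries} \label{s:prelim}

In this section and the next, vector spaces, rings, schemes, and Lie algebras are super, unless we call them ordinary. Subspaces are graded, and $\Sym$ and $\Lambda$ follow the sign rule. We write $\dim$ and $\codim$ for total dimension and codimension. A {\bf point} always means a $\bk$-point.

\subsection{Polynomial functors}

Let $\cV$ be the category of (possibly infinite) direct sums of Schur functors $\bS_{\lambda}$ and their parity shifts. We identify an object $X$ with the representation $X(\bk^{\infty|\infty})$ of $\gl_{\infty|\infty}$; morphisms are even maps of representations. This is a semisimple symmetric tensor category, and polynomial representations of $\GL$ are its finite length objects that involve no parity shifts. Objects are graded, with $\bS_{\lambda}$ in degree $|\lambda|$, and $X_+$ denotes the positive degree part of $X$. We write $V$ both for a variable vector space and for the identity functor. The representation $\bS_{\lambda}(\bk^{r|s})$ is nonzero if and only if $\lambda_{r+1} \le s$, and the nonzero ones are absolutely irreducible and pairwise non-isomorphic. See \cite[\S 3.2]{chengwang} and \cite[\S 2]{spectrum} for these facts.

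An element $f \in X(\bk^m)$ is {\bf multilinear} if it has weight $(1, \ldots, 1)$. If $f$ is even or odd then it defines a map $V^{\otimes m} \to X$ of the same parity, written $f(v_1, \ldots, v_m)$, whose image is the subobject generated by $f$. Every nonzero object has a nonzero multilinear element. The {\bf derivative} $DX$ is defined by letting $(DX)(V)$ be the part of $X(V \oplus \bk e)$ of weight one in the even vector $e$. Thus $D\bS_{\lambda}$ is the sum of the $\bS_{\mu}$ with $\mu$ obtained by deleting a box from $\lambda$.

Let $\rk X$ be the supremum of the ranks of the partitions in $X$, with $\rk 0=0$. Note that $\rk \bS_{\lambda} \le a$ if and only if $\bS_{\lambda}(\bk^{a|a}) \ne 0$. We have
\begin{equation} \label{eq:rank}
\rk \bS_{\lambda} \le \sqrt{|\lambda|}, \qquad \rk(X \otimes Y) \le \rk X+\rk Y, \qquad \rk X \le \rk DX+1.
\end{equation}
The middle inequality holds because if $\bS_{\nu}$ appears in $\bS_{\lambda} \otimes \bS_{\mu}$ then $\bS_{\lambda}(V) \otimes \bS_{\mu}(V')$ appears in $\bS_{\nu}(V \oplus V')$.

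\subsection{Tame modules}

Algebras, ideals, and modules are now taken in $\cV$. Let $A=A_0 \otimes \Sym(E_+)$, where $A_0$ is a finitely generated commutative $\bk$-algebra and $E_+ \in \cV$ has finite length and positive degrees. An $A$-module is {\bf finitely generated} if it is a quotient of $A \otimes F$ with $F$ of finite length. For any $A$-module $M$, let $\rH_j(M)=\Tor_j^{\Sym(E_+)}(M, \bk)$ be the homology of the Koszul complex $\Lambda^{\bullet}(E_+) \otimes M$. We say that $M$ is {\bf tame} if it is finitely generated and there is a constant $c$ such that $\rk \rH_j(M) \le c(\sqrt{j}+1)$ for all $j \ge 0$.

\begin{lemma} \label{lem:tame}
Let $M$ be a finitely generated $A$-module, and let $N$ be a submodule.
\begin{enumerate}
\item[(a)] If $M$ is tame then each $\rH_j(M)$ is concentrated in finitely many degrees.
\item[(b)] If $M/N$ is tame then $N$ is finitely generated.
\item[(c)] If two of $N$, $M$, and $M/N$ are tame then so is the third.
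\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $a=\rk \rH_j(M)$. The ring $A(\bk^{a|a})$ is noetherian, so $\rH_j(M)(\bk^{a|a})$ is a finitely generated $A_0$-module. It thus occupies finitely many degrees, and no constituent of $\rH_j(M)$ vanishes on $\bk^{a|a}$.

(b) The exact sequence $\rH_1(M/N) \to \rH_0(N) \to \rH_0(M)$ shows that $a=\rk \rH_0(N)$ is finite. Choose a finitely generated submodule $N'$ of $N$ with $N'(\bk^{a|a})=N(\bk^{a|a})$. Then $\rH_0(N/N')$ has rank $\le a$ and vanishes on $\bk^{a|a}$, so it is zero. Thus $N=N'$ by the graded Nakayama lemma.

(c) This follows from (b) and the long exact sequence.
\end{proof}

The next lemma is due to Snowden \cite[\S 3]{spectrum}. We include a proof since we allow parity shifts.

\begin{lemma} \label{lem:nil}
Let $M$ be a finitely generated $A$-module and let $I$ be a finitely generated ideal. Suppose that $I(V)$ vanishes at all points of the support of $M(V)$, for all sufficiently large finite dimensional $V$. Then a power of $I$ annihilates $M$.
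\end{lemma}

\begin{proof}
Let $\overline{A}$ be the quotient of $A$ by the annihilator of $M$, and let $V$ be finite dimensional. If $V'$ is large and finite dimensional then a power of $I(V)$ kills $M(V \oplus V')$. For $V'' \supset V'$, the module $M(V \oplus V'')$ is generated by the $\gl(V'')$-translates of $M(V \oplus V')$, and so is killed by the same power. Thus $I(V)$ has nilpotent image in $\overline{A}(V)$.

We may assume that $I$ is generated by one even or odd multilinear element $f$, of degree $d$. Consider the span of $f(V_1, \ldots, V_d)$ in $\overline{A}(V_1 \oplus \cdots \oplus V_d)$. We claim that it is nilpotent if $V_1, \ldots, V_i$ are copies of $\bk^{\infty|\infty}$ and the remaining spaces are finite dimensional. We have just proved this for $i=0$. Assume it for $i-1$. The $n$th power of the span is a polynomial representation of $\gl(V_i)$ of degree $n$. Applying the inductive hypothesis with $\bk^{1|1}$ in place of $V_i$, we see that its weights with respect to one even and one odd basis vector are bounded by a constant $b$ independent of $n$. Hence its partitions have at most $b$ rows and $b$ columns, and it vanishes for $n>b^2$. This proves the claim. The case $i=d$ shows that, for large $n$, the map $V^{\otimes dn} \to \overline{A}$ given by the $n$th power of $f$ kills a tensor product of linearly independent vectors. It is therefore zero.
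\end{proof}

\subsection{Grassmannians} \label{ss:grass}

Fix $Q=\bk^{r|s}$. Let $R=\bk^{\infty|\infty}$, and let $\fp \subset \gl(Q \oplus R)$ be the stabilizer of $R$. Its nilradical is $\Hom(Q,R)$, and we regard $Q$ as the quotient $(Q \oplus R)/R$. Let $\cP$ be the category of $\fp$-modules that are subquotients of $X(Q \oplus R)$ for some $X \in \cV$. This is a Grothendieck abelian tensor category, and its objects inherit a grading from $\cV$. They are semisimple over $\gl(Q) \times \gl(R)$. Filtering by the degree in $Q$, we see that each graded piece has a finite filtration with semisimple quotients, and that the simple objects are the nonzero $\bS_{\mu}(Q) \otimes \bS_{\lambda}(R)$, up to parity. The rank of an object of $\cP$ means its rank as a functor of $R$.

We regard $X \in \cV$ as an object of $\cP$ by restriction. Let $\Gamma \colon \cP \to \cV$ be the right adjoint to restriction. For $V=Q \oplus R_0$ with $R_0$ finite dimensional, let $\Gr(V)$ be the Grassmannian of rank $r|s$ quotients of $V$. Evaluating $Y \in \cP$ on $R_0$ gives a representation of the stabilizer of $R_0$, and thus a homogeneous quasi-coherent sheaf $\widetilde{Y}$ on $\Gr(V)$. The functor $Y \mapsto \widetilde{Y}$ is exact and compatible with tensor products. We emphasize that $\rR^p\Gamma$ below is the derived functor computed in $\cP$; we do not claim that it agrees with sheaf cohomology for $p>0$.

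\begin{lemma} \label{lem:grass}
Let $X \in \cV$ and $Y \in \cP$.
\begin{enumerate}
\item[(a)] The functor $\rR^p\Gamma$ preserves degrees, direct sums, and finite length, and $\rR^p\Gamma(X \otimes Y)$ is naturally isomorphic to $X \otimes \rR^p\Gamma(Y)$.
\item[(b)] If $R_0$ contains $\bk^{1|1}$ then $\Gamma(Y)(V)=\rH^0(\Gr(V), \widetilde{Y})$.
\item[(c)] There is a constant $c$, depending only on $r$ and $s$, such that if $\rk Y \le a$ then $\rR^p\Gamma(Y)$ has rank $\le a+c$, and vanishes for $p>c(a+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $F \in \cV$. Polarization identifies $\gl(R)$-maps $Y \to F(Q \oplus R)$ with $\gl(R)$-maps $\Sym(\Hom(Q,R)) \otimes Y \to F(R)$. Since $\Sym(\Hom(Q,R))$ is the enveloping algebra of the nilradical, this says that $F(Q \oplus R)$ is coinduced from $F(R)$ (compare \cite{ss-gl}). Hence
\begin{displaymath}
\Hom_{\cP}(Y, F(Q \oplus R) \otimes \bS_{\mu}(Q))=\Hom_{\gl(Q) \times \gl(R)}(Y, F(R) \otimes \bS_{\mu}(Q)).
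\end{displaymath}
It follows that direct sums of the objects $F \otimes \bS_{\mu}(Q)$ are injective, that every object embeds into such a sum, and that
\begin{equation} \label{eq:gamma}
\Gamma(F \otimes \bS_{\mu}(Q))=F \otimes \bS_{\mu} \qquad \text{if $\mu_{r+1} \le s$.}
\end{equation}
A finite length object has a resolution by finite length injectives of this form. All of (a) now follows by computing with these resolutions.

(b) The counit gives a map from the left side to the right side. Both are left exact in $Y$ and commute with direct sums, so it suffices to treat $Y=F \otimes \bS_{\mu}(Q)$. As $\widetilde{F}$ is a trivial bundle, we may take $F=\bk$. Now $\Gr(V)$ is the quotient by $\GL(Q)$ of the space of surjections $V \to Q$. The complement of this space in $\Hom(V,Q)$ has even codimension at least two, so its ring of functions is $\Sym(V \otimes Q^*)$. The right side is therefore $(\Sym(V \otimes Q^*) \otimes \bS_{\mu}(Q))^{\GL(Q)}$. By the Cauchy formula, this agrees with \eqref{eq:gamma}.

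(c) We may assume $Y=\bS_{\mu}(Q) \otimes \bS_{\lambda}(R)$, where $\mu$ has rank $\le r+s$. Applying $\bS_{\mu}$ to the complex $R \to Q \oplus R$ gives a finite left resolution of $\bS_{\mu}(Q)$ by sums of objects $\bS_{\alpha}(Q \oplus R) \otimes \bS_{\beta}(R)$, with $\alpha$ and $\beta$ of rank $\le r+s$. By (a) and \eqref{eq:rank}, we are reduced to the case $Y=\bS_{\lambda}(R)$.

Let $n=|\lambda|$, which we may assume positive, and let $W$ be an ordinary vector space of large dimension. Then $\bS_{\lambda}(R)$ is the multiplicity space of $\bS_{\lambda^{\dag}}(W)$ in $\Lambda^n(R \otimes W)$, where $\lambda^{\dag}$ is the transpose. The object $\Lambda^n(R \otimes W)$ has an injective resolution with $p$th term $\Lambda^{n-p}((Q \oplus R) \otimes W) \otimes \Sym^p(Q \otimes W)$. By \eqref{eq:gamma}, applying $\Gamma$ gives the Koszul complex with $p$th term
\begin{displaymath}
\Lambda^{n-p}(V \otimes W) \otimes (\Sym(V \otimes W)/I)_p,
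\end{displaymath}
where $I$ is the sum of the $\bS_{\kappa}(V) \otimes \bS_{\kappa}(W)$ with $\kappa_{r+1}>s$. The multiplicity space of $\bS_{\lambda^{\dag}}(W)$ in this term is a sum of functors $\bS_{\nu} \otimes \bS_{\kappa}$ with $\nu \subset \lambda$ and $\kappa_{r+1} \le s$. This gives the bound on the rank.

We also see that $\rR^p\Gamma(\bS_{\lambda}(R))$ is the multiplicity space of $\bS_{\lambda^{\dag}}(W)$ in $\Tor_{n-p-1}(I, \bk)_n$, which can be computed with $V$ ordinary. By \cite{dep}, $I$ is the ideal generated by the summand indexed by the $(r+1) \times (s+1)$ rectangle. Its syzygies were determined by Raicu and Weyman \cite[Theorem~3.1]{rw}. Their formula shows that for each constituent $\bS_{\alpha}(V) \otimes \bS_{\beta}(W)$ of $\Tor_i(I, \bk)_n$ there is a $q \ge 0$ such that $\alpha$ and $\beta$ contain the $(r+1+q) \times (s+1+q)$ rectangle and
\begin{displaymath}
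n-i \le (r+1+q)(s+1+q)-q^2-2q=(r+1)(s+1)+q(r+s).
\end{displaymath}
In our case $\beta=\lambda^{\dag}$ and $n-i=p+1$. Thus $q<\rk \bS_{\lambda}$, and the vanishing follows.
\end{proof}

\section{The polynomial case} \label{s:main}

Our induction replaces $V$ by $Q \oplus R$, which creates many new generators. To keep these from counting against us, we remember the action of $\Hom(Q,R)$, and count only the generators that it kills. The following definitions formalize this.

A {\bf framed algebra} is an algebra $A=S \otimes \Sym(E)$ together with a map $\delta \colon \fu \otimes E \to S \otimes E$ in $\cV$. Here $S$ is an ordinary finitely generated commutative $\bk$-algebra, $E \in \cV$ has finite length and degree $\le 3$, and $\fu=W \otimes V$ for some finite dimensional vector space $W$. We extend $\delta$ so that each element $\xi$ of $\fu$ acts on $A$ by an $S$-linear derivation $\delta_{\xi}$. Note that $\delta_{\xi}$ raises degrees by one, and that $A_0=S \otimes \Sym(E_0)$. A {\bf $\delta$-module} is a finitely generated $A$-module $M$ with a map $\nabla \colon \fu \otimes M \to M$ satisfying the Leibniz rule $\nabla_{\xi}(am)=\delta_{\xi}(a)m \pm a \nabla_{\xi}(m)$. The goal of this section is the following result.

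\begin{proposition} \label{prop:main}
Every $\delta$-module over a framed algebra is tame.
\end{proposition}

\begin{corollary}
Theorem~\ref{thm:poly} holds.
\end{corollary}

\begin{proof}
Taking $S=\bk$ and $W=0$, we see that every finitely generated $\Sym(\bE)$-module is tame. Now apply parts (a) and (b) of Lemma~\ref{lem:tame}.
\end{proof}

For a point $\sigma$ of $\Spec(S)$, let $K^{\sigma}$ be the largest subobject of $E$ killed by the specialization of $\delta$ at $\sigma$. Equivalently, $K^{\sigma}$ is the kernel of the map
\begin{equation} \label{eq:K}
E \to W^* \otimes DE, \qquad y \mapsto (w \mapsto \delta_{w \otimes e}(y)|_{\sigma}).
\end{equation}
Let $n_d$ be the maximum over $\sigma$ of the length of the degree $d$ part of $K^{\sigma}$. The {\bf type} of $A$ is the triple $(n_3,n_2,n_1)$, and we order types lexicographically. For the rest of this section we fix $A$, and assume that Proposition~\ref{prop:main} holds for all framed algebras of smaller type.

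\subsection{Torsion}

Put $C=\Sym(E_+)$. For an $A$-module $M$, let $M_{\tors}$ be the sum of the subobjects that are killed by a nonzero ideal of $C$. A product of nonzero ideals of $C$ is nonzero, as one sees by multiplying elements in disjoint sets of variables. Thus $M/M_{\tors}$ has no torsion. If $M$ is a $\delta$-module then $M_{\tors}$ is stable under $\nabla$: if $J$ kills $F$ then $J^2$ kills $\nabla(\fu \otimes F)$.

\begin{lemma} \label{lem:inj}
If $M_{\tors}=0$ then the multiplication map $DE \otimes M \to DM$ is injective.
\end{lemma}

\begin{proof}
Suppose that $\sum_{i=1}^n y_i(e) m_i=0$ in $M(V \oplus \bk e)$, where $V$ is finite dimensional, the $y_i \in (DE)(V)$ are linearly independent, $m_i \in M(V)$, and all of these elements are even or odd. Let $V'$ have a basis $e_1, \ldots, e_n$, with $e_a$ of the same parity as $y_a$. Substituting $e_a$ for $e$ gives relations $\sum_i \pm y_i(e_a) m_i=0$. The coefficients of this $n \times n$ system are independent variables of $C(V \oplus V')$, and the diagonal ones are even. Let $h$ be the determinant of the matrix obtained by replacing the odd entries by zero. Then $h$ is not nilpotent, and the system becomes invertible once $h$ is inverted. So a power of $h$ kills each $m_i$.

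If $h^N m=0$ then $h^{N+1} \xi m=0$ for every $\xi \in \gl_{\infty|\infty}$. Thus every element of the subobject $F$ generated by $m_i$ is killed by a power of $h$. Let $V''=\bk^{\infty|\infty}$. Then $F(V \oplus V' \oplus V'')$ is finitely generated over $\gl(V'')$, whose action commutes with $h$, so one power of $h$ suffices. Hence the annihilator of $F$ in $C$ is nonzero, and $m_i=0$.
\end{proof}

Let $\Sigma \in \cV$ be simple of degree $d \in \{1,2,3\}$. Let $U=\Hom(\Sigma, E)$, an ordinary vector space, so that $\Sigma \otimes U \subset E$. Fix an even or odd surjection $V^{\otimes d} \to \Sigma$. For $u \in U$, write $\langle u; v_1, \ldots, v_d \rangle$ for the resulting element of $E(V)$. Let $x$ be a point of $\Spec A(V)$, lying over $\sigma \in \Spec(S)$. A {\bf vanishing datum} at $x$ consists of such a $\Sigma$, a nonzero subspace $U' \subset U$, and subspaces $R_1, \ldots, R_d, R$ of $V$, such that
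\begin{equation} \label{eq:datum}
\Sigma \otimes U' \subset K^{\sigma}, \qquad R \subset R_1 \cap \cdots \cap R_d, \qquad \text{$\langle U'; R_1, \ldots, R_d \rangle$ vanishes at $x$.}
\end{equation}
The {\bf shape} $\tau$ of the datum records $\Sigma$, the dimension of $U'$, and the super dimensions of the $V/R_i$ and $V/R$. Put $|\tau|=\codim R$. There are finitely many shapes with $|\tau|$ below a given bound. The proof of the next lemma is a multilinear form of the differentiation argument of \cite{draisma}.

\begin{lemma} \label{lem:slice}
Let $I$ be a $\delta$-stable ideal of $A$ with $I \cap C \ne 0$. There is a constant $c$ such that, for all $V$, every point of $\Spec (A/I)(V)$ admits a vanishing datum with $|\tau| \le c$.
\end{lemma}

\begin{proof}
Choose $n$ such that $I$ meets $\Sym^{\le n}(E_+)$ nontrivially. Let $x$ be a point as in the statement, lying over $\sigma$, and put $K=K^{\sigma}$. Write $E=K_0 \oplus \overline{E}$, and let $A \to \Sym(\overline{E})$ be the surjection that evaluates $S$ and $K_0$ at $x$. The derivations $\delta_{\xi}$ descend to $\Sym(\overline{E})$. The image $\overline{I}$ of $I$ is stable under them and vanishes at $x$. Let $F$ be the top degree piece of $\overline{I} \cap \Sym^{\le n}(\overline{E})$. It is nonzero, has degree $\le 3n$, and is killed by $\delta$.

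We claim that $F \subset \Sym(K_+)$. Let the $y_{\alpha}$ be a basis of a complement to $K_+$ in $\overline{E}$. For $f \in F$ and $w \in W$, we have
\begin{displaymath}
0=\delta_{w \otimes e}(f)=\sum_{\alpha} \delta_{w \otimes e}(y_{\alpha}) \, \frac{\partial f}{\partial y_{\alpha}}
\end{displaymath}
in $DE \otimes \Sym(\overline{E})$. The images of the $y_{\alpha}$ under \eqref{eq:K} are linearly independent. So these partial derivatives vanish, which proves the claim.

Let $\fq$ be the largest subobject of $\Sym(K_+)$ such that $\fq(V)$ vanishes at $x$. It contains $F$. Choose a nonzero even or odd multilinear element $f$ of $\fq$ of least degree $m$; then $1 \le m \le 3n$. Write $f$ in terms of bases for the multilinear parts of $K_+$. Each monomial determines a set partition of $\{1, \ldots, m\}$, with one block for each factor. Let $d \le 3$ be the largest size of a block that occurs. After renumbering, we have
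\begin{displaymath}
f(v_1, \ldots, v_m)=\sum_{\alpha} \pm z_{\alpha}(v_1, \ldots, v_d) f_{\alpha}(v_{d+1}, \ldots, v_m)+f'(v_1, \ldots, v_m),
\end{displaymath}
where the $z_{\alpha}$ are a basis for the multilinear part of $K_d$, some $f_{\alpha}$ is nonzero, and in each monomial of $f'$ the set $\{1, \ldots, d\}$ meets at least two blocks. \emph{Since $d \le 3$, it meets one of these blocks in exactly one element.}

By the minimality of $m$, we can fix even or odd vectors $v_{d+1}, \ldots, v_m \in V$ such that the values $c_{\alpha}$ of $f_{\alpha}(v_{d+1}, \ldots, v_m)$ at $x$ are not all zero. Consider the linear forms on $V$ obtained by evaluating a multilinear basis element of $K_+$ at $x$, with all arguments but one chosen from these vectors. Their common kernel $R$ has codimension bounded in terms of $n$ and $E$. If $v_1, \ldots, v_d \in R$ then every monomial of $f'$ vanishes at $x$. So the nonzero element $z=\sum \pm c_{\alpha} z_{\alpha}$ has the property that $z(R, \ldots, R)$ vanishes at $x$. The subobject of $K_d$ generated by $z$ contains a simple object $\Sigma \otimes u$, and $(\bk u, R, \ldots, R, R)$ is the required datum.
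\end{proof}

\subsection{Incidence schemes}

Fix a shape $\tau$. We use the notation of \S \ref{ss:grass}, with $r|s$ the super dimension of $V/R$. Let $T$ be the closed subscheme of $\Spec(S) \times \Gr(\dim U', U)$ on which the map $\fu \otimes \Sigma \otimes \cU' \to \cO \otimes E$ vanishes, where $\cU'$ is the tautological subbundle. It is an ordinary scheme, projective over $S$. For finite dimensional $V$, the conditions \eqref{eq:datum} define a scheme $Z'(V)$, proper over $\Spec A(V)$, that parametrizes vanishing data of shape $\tau$. Forgetting the $R_i$, let
\begin{displaymath}
Z(V) \subset \Spec A(V) \times_S T \times \Gr(V)
\end{displaymath}
be the scheme-theoretic image of $Z'(V)$.

We need to describe $Z(V)$ uniformly in $V$. By a {\bf $\cP$-sheaf} we mean a quasi-coherent sheaf on $T$ with an $\cO_T$-linear action of $\fp$ whose sections on affine opens belong to $\cP$. For a $\cP$-sheaf $\cN$, define $\rR^p\Gamma_T(\cN)$ by applying $\rR\Gamma$ to the \v{C}ech complex of a finite affine cover of $T$. Thus $\Gamma_T(\cN)=\Gamma(\rH^0(T, \cN))$, and there is a spectral sequence
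\begin{equation} \label{eq:leray}
\rR^p\Gamma(\rH^q(T, \cN)) \implies \rR^{p+q}\Gamma_T(\cN).
\end{equation}
When $V=Q \oplus R$ and the subspace $R$ is fixed, the choices of $R_1, \ldots, R_d$ are parametrized by a product $\Phi$ of Grassmannians of $Q$, which does not depend on $R$. Let $\fc$ be the ideal of $\cO_{T \times \Phi} \otimes_S A(Q \oplus R)$ generated by $\langle \cU'; R_1, \ldots, R_d \rangle$. Let $\fb$ be the ideal of $\cO_T \otimes_S A(Q \oplus R)$ consisting of sections whose pullback lies in $\fc$, and let $\cB$ be the quotient by $\fb$. The construction is equivariant, so $\cB$ is an algebra in $\cP$-sheaves. The ideal $\fb$ contains $\Sigma(R) \otimes \cU'$. It is $\delta$-stable, since $\delta$ kills the generators of $\fc$. Therefore
\begin{displaymath}
\fa_{\tau}=\ker(A \to \Gamma_T(\cB))
\end{displaymath}
is a $\delta$-stable ideal of $A$.

Since $\GL(V) \to \Gr(V)$ is Zariski locally trivial, the image $Z(V)$ can be computed on one fiber over $\Gr(V)$. It is thus the relative spectrum of $\widetilde{\cB}$ over $T \times \Gr(V)$. From now on, $V$ is finite dimensional and large enough that Lemma~\ref{lem:grass}(b) applies to the finitely many shapes under discussion. For every $\cB$-module $\cN$ in $\cP$-sheaves, we then have
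\begin{equation} \label{eq:sections}
\Gamma_T(\cN)(V)=\rH^0(Z(V), \widetilde{\cN}).
\end{equation}
In particular, $\Spec (A/\fa_{\tau})(V)$ is the scheme-theoretic image of $Z'(V)$ in $\Spec A(V)$. By properness, its points are exactly those that admit a datum of shape $\tau$.

For shapes with the same $\Sigma$, write $\tau'<\tau$ if the tuple
\begin{displaymath}
(\codim U', \codim R_1, \ldots, \codim R_d, \codim R) \in \bN^{d+2}
\end{displaymath}
is lexicographically smaller for $\tau'$ than for $\tau$. This order is well-founded. Let $\Theta(\tau)$ be the finite set of shapes $\tau'<\tau$ with $|\tau'| \le 2|\tau|$, and let $\Omega(V) \subset \Spec A(V)$ be the open set of points admitting no datum with shape in $\Theta(\tau)$.

\begin{lemma} \label{lem:birat}
The map $Z(V) \to \Spec (A/\fa_{\tau})(V)$ is an isomorphism over $\Omega(V)$.
\end{lemma}

\begin{proof}
Both schemes are scheme-theoretic images of $Z'(V)$, so it suffices to show that $Z'(V) \to \Spec A(V)$ is a closed immersion over $\Omega(V)$. A proper map with finite fibers is finite. By Nakayama's lemma, it is thus enough to show that the fiber over a point $x \in \Omega(V)$ is empty or equal to $\Spec(\bk)$. If not, the fiber has a non-constant point $(U', R_1, \ldots, R_d, R)$ with values in an algebra $B$ of dimension two: either $B=\bk \times \bk$, or $B=\bk[\epsilon]/(\epsilon^2)$ with $\epsilon$ even or odd.

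For a free summand $N$ of $V \otimes B$, let $N^+$ be the smallest subspace of $V$ with $N \subset N^+ \otimes B$, and let $N^-$ be the largest with $N^- \otimes B \subset N$. Use the same notation for $U$. As $N^-$ is the kernel of $V \to (V \otimes B)/N$, its codimension is at most twice the corank of $N$. If $N$ is non-constant then the codimension of $N^+$ is strictly less than the corank of $N$.

In the list $U', R_1, \ldots, R_d, R$, replace the first non-constant term $N$ by $N^+$, and every other term $N$ by $N^-$. The first two conditions in \eqref{eq:datum} clearly still hold. So does the third: once all other arguments are fixed constant vectors, we have a linear form defined over $\bk$ that kills $N$, and such a form kills $N^+$. We have thus produced a datum at $x$ with shape in $\Theta(\tau)$, a contradiction.
\end{proof}

Let $M$ be a $\delta$-module, and put $\cM=\cB \otimes_A M$. Let $\cH_j$ be the $j$th homology of the Koszul complex $\Lambda^{\bullet}(E_+) \otimes \cM$ of $\cP$-sheaves. The next lemma is where the induction on type is used.

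\begin{lemma} \label{lem:local}
There is a constant $c$ such that $\rk \cH_j \le c(\sqrt{j}+1)$ for all $j$. Each $\cH_j$ is concentrated in finitely many degrees.
\end{lemma}

\begin{proof}
Cover $T$ by finitely many affine opens $\Spec(S')$, on each of which $\cU'$ has a constant complement $U'' \subset U$. We work on one of them, and regard everything as a functor of $R$. Let $E'$ be obtained from $E(Q \oplus R)$ by replacing the summand $\Sigma(R) \otimes U$ of $E(R)$ with $\Sigma(R) \otimes U''$. Then
\begin{displaymath}
A'=S' \otimes \Sym(E')=(S' \otimes_S A(Q \oplus R))/(\Sigma(R) \otimes \cU').
\end{displaymath}
Let $\fu'=(W \oplus Q^*) \otimes R$. It acts on $S' \otimes E(Q \oplus R)$, the first summand through $\delta$ and the second as the nilradical of $\fp$. Both kill $\Sigma(R) \otimes \cU'$. So $A'$ is a framed algebra, and the module $M'$ of sections of $\cM$ is a $\delta$-module for it.

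We now compute the type of $A'$. Take a point $(\sigma, U')$ of $\Spec(S')$. The largest subobject of $E(Q \oplus R)$ killed by $Q^* \otimes R$ is $E(R)$, so the largest one killed by $\fu'$ is $K^{\sigma}(R)$. The action of $\fu'$ raises the degree in $R$ by one, and passing to $E'$ only changes degree $d$. Hence, in degrees $\ge d$, the largest subobject of $E'$ killed by $\fu'$ agrees with $K^{\sigma}/(\Sigma \otimes U')$. So $n_d$ drops, and $n_i$ does not increase for $i>d$. Thus $A'$ has smaller type than $A$, and $M'$ is tame over $A'$.

Finally, $S' \otimes E_+(Q \oplus R)$ is the direct sum of $S' \otimes E_+(Q)$, $\Sigma(R) \otimes \cU'$, and $S' \otimes E'_+$, and $\cU'$ is free over $S'$. The module of sections of $\cH_j$ therefore has a finite filtration by subquotients of the objects
\begin{displaymath}
\Lambda^a(E_+(Q)) \otimes \Lambda^b(\Sigma(R)^{\oplus \dim U'}) \otimes \rH_{j-a-b}(M').
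\end{displaymath}
The first two factors have ranks $0$ and $\le \sqrt{3j}$, so the bound follows from \eqref{eq:rank}. The last statement follows as in Lemma~\ref{lem:tame}(a), by evaluating on $R=\bk^{m|m}$ with $m=\rk \cH_j$.
\end{proof}

\subsection{Pushing forward}

Let $\Theta$ be a finite set of shapes. We say that a $\delta$-module $M$ is {\bf supported on $\Theta$} if, for all large $V$, every point in the support of $M(V)$ admits a datum with shape in $\Theta$.

\begin{lemma} \label{lem:push}
A $\delta$-module supported on a finite set of shapes is tame.
\end{lemma}

\begin{proof}
Let $(\ast_{\tau})$ be the statement that every $\delta$-module killed by $\fa_{\tau}$ is tame. Suppose this holds for all $\tau \in \Theta$. Then each $A/\fa_{\tau}$ is tame, so $\fa_{\tau}$ is finitely generated by Lemma~\ref{lem:tame}(b). By Lemma~\ref{lem:nil}, a $\delta$-module supported on $\Theta$ is killed by a product of these ideals, with repetitions. It thus has a finite filtration whose quotients are $\delta$-modules, each killed by some $\fa_{\tau}$, and so it is tame. It therefore suffices to prove $(\ast_{\tau})$ for all $\tau$. By induction on $\tau$, we may assume that all $\delta$-modules supported on $\Theta(\tau)$ are tame.

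Let $M$ be a $\delta$-module killed by $\fa_{\tau}$, and put $N^p=\rR^p\Gamma_T(\cM)$. By Lemma~\ref{lem:grass}(a), the actions of $A$ and $\fu$ on $\cM$ induce actions on $N^p$ satisfying the Leibniz rule, and the natural map $M \to N^0$ respects them. Each graded piece of $N^p$ is finitely generated over $A_0$. Indeed, each graded piece of $\cM$ has a finite filtration whose quotients are tensor products of a coherent $\cO_T \otimes_S A_0$-module with a simple object of $\cP$, and $T$ is projective over $S$. We proceed in four steps.

\textit{Step 1: over $\Omega(V)$, the map $M(V) \to N^0(V)$ is an isomorphism, and $N^p(V)$ vanishes for $p>0$.} Let $h \in A(V)$ be an even element whose nonvanishing locus lies in $\Omega(V)$. By \eqref{eq:sections} and Lemma~\ref{lem:birat}, the functor $\cN \mapsto \Gamma_T(\cN)(V)[1/h]$ on $\cB$-modules is given by taking sections over the affine scheme $\Spec (A/\fa_{\tau})(V)[1/h]$. It is therefore exact, and takes $\cM$ to $M(V)[1/h]$. To obtain the vanishing by dimension shifting, it suffices to embed each $\cB$-module $\cN$ in a $\Gamma_T$-acyclic $\cB$-module. Let $\{T_i\}$ be a finite affine cover of $T$, and embed $\cN(T_i)$ in an injective object $I_i$ of the category of $\cB(T_i)$-modules in $\cP$. As $\cB(T_i) \otimes_{\bk} -$ is exact, $I_i$ is injective in $\cP$. The sum of the pushforwards of the $I_i$ to $T$ contains $\cN$, and is acyclic by \eqref{eq:leray}.

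\textit{Step 2: bounding hypercohomology.} Let $\bH^i$ be the hypercohomology of $\Lambda^{\bullet}(E_+) \otimes \cM$ with respect to $\Gamma_T$. This complex is bounded in each degree of the grading, so we have convergent spectral sequences
\begin{displaymath}
\rR^p\Gamma_T(\cH_j) \implies \bH^{p-j}, \qquad \rH_j(N^p) \implies \bH^{p-j}.
\end{displaymath}
The second one uses Lemma~\ref{lem:grass}(a). By Lemma~\ref{lem:local}, Lemma~\ref{lem:grass}(c), and \eqref{eq:leray}, there is a constant $c$ such that $\rR^p\Gamma_T(\cH_j)$ has rank at most $c(\sqrt{j}+1)$ and vanishes for $p>c(\sqrt{j}+1)$. It is also concentrated in finitely many degrees. Thus the terms contributing to $\bH^i$ satisfy $j+i \le c(\sqrt{j}+1)$. There are none for $i \gg 0$, and in general they have $j=O(|i|+1)$. We conclude that $\bH^i=0$ for $i$ greater than some $i_0$, that each $\bH^i$ is concentrated in finitely many degrees, and that $\rk \bH^{-j}=O(\sqrt{j}+1)$ for $j \ge 0$.

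\textit{Step 3: $N^p=0$ for $p>i_0$.} In the second spectral sequence, the differentials entering the position of $\rH_j(N^p)$ come from subquotients of $\rH_{j+\ell}(N^{p+\ell-1})$, with $\ell \ge 2$. No nonzero differential leaves this position if $j=0$ or $p=0$. Suppose that $N^p$ is nonzero in degree $n$ for some $p>i_0$, and take such a pair $(p,n)$ with $n$ minimal. Then $\rH_0(N^p)$ is nonzero in degree $n$, while all the $\rH_{\ell}(N^{p+\ell-1})$ vanish in that degree. So $\bH^p \ne 0$, a contradiction.

\textit{Step 4: every $N^p$ is tame.} We use descending induction on $p$, which is possible by Step~3. Suppose $N^{p'}$ is tame for all $p'>p$. Then $\bH^p$ and the finitely many nonzero $\rH_{\ell}(N^{p+\ell-1})$ are concentrated in finitely many degrees, by Step~2 and Lemma~\ref{lem:tame}(a). The same is therefore true of $\rH_0(N^p)$. So $N^p$ is finitely generated, and is a $\delta$-module. If $p>0$ then it is supported on $\Theta(\tau)$ by Step~1, and hence tame. If $p=0$ then $\rk \rH_j(N^0)$ is at most the maximum of the ranks of $\bH^{-j}$ and of the $\rH_{j+\ell}(N^{\ell-1})$ with $2 \le \ell \le i_0+1$. Thus $N^0$ is tame as well.

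We can now finish the proof. By Step~1, the cokernel of $M \to N^0$ is supported on $\Theta(\tau)$, so it is tame. By Lemma~\ref{lem:tame}, the image is tame and the kernel is finitely generated. The kernel is then a $\delta$-module supported on $\Theta(\tau)$, so it too is tame. Hence $M$ is tame.
\end{proof}

The module $L$ in the following argument is an analog of the derivative of an FI-module \cite{ce}.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $M$ be a $\delta$-module that is a quotient of $A \otimes F$, with $F$ of finite length and degree $\le g$. We use induction on $g$; if $g<0$ then $M=0$. Put $\overline{M}=M/M_{\tors}$. By Lemma~\ref{lem:inj}, we have an exact sequence of $A$-modules
\begin{displaymath}
0 \to DE \otimes \overline{M} \to D\overline{M} \to L \to 0.
\end{displaymath}
The map $\nabla$ acts on $D\overline{M}$. It preserves the submodule $DE \otimes \overline{M}$, since $\delta$ carries $DE$ into $S \otimes DE$. Moreover, $L$ is a quotient of $A \otimes DF$. Thus $L$ is a $\delta$-module, and is tame by induction on $g$. Applying $D$ to the Koszul complex of $\overline{M}$ gives the total Koszul complex of the two-term complex $DE \otimes \overline{M} \to D\overline{M}$. Hence $D\rH_j(\overline{M})=\rH_j(L)$, and $\overline{M}$ is tame by \eqref{eq:rank}.

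By Lemma~\ref{lem:tame}(b), $M_{\tors}$ is finitely generated. It is therefore a $\delta$-module killed by a nonzero ideal of $C$. Its annihilator in $A$ is $\delta$-stable by the Leibniz rule. So $M_{\tors}$ is supported on a finite set of shapes by Lemma~\ref{lem:slice}, and is tame by Lemma~\ref{lem:push}. Hence $M$ is tame. This completes the induction on type.
\end{proof}

\section{A counterexample} \label{s:counter}

We return to ordinary vector spaces, and let $\bk$ have characteristic $p>0$. Identify $\Sym(\bV \otimes \bV)$ with $\bk[x_{i,j}]$, on which $\GL \times \GL$ acts by row and column operations. For $n \ge 2$, put
\begin{displaymath}
w_n=(x_{1,1} x_{2,2} \cdots x_{n,n})^{p-1} \cdot x_{1,2} x_{2,3} \cdots x_{n-1,n} x_{n,1}.
\end{displaymath}
Cycles also underlie the characteristic~2 example of \cite{ganapathy}. Here we detect them by counting Euler circuits, which works for every $p$.

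\begin{proposition}
The element $w_n$ does not belong to the $\GL \times \GL$-stable ideal generated by $w_2, \ldots, w_{n-1}$. Consequently, $\Sym(\bV \otimes \bV)$ is not $\bG$-noetherian for any $\bG \in \{\bO, \Sp, \GL\}$.
\end{proposition}

\begin{proof}
Call a directed multigraph {\bf regular} if all in-degrees and out-degrees equal $p$. Let $\ec(H)$ be the number of Euler circuits of $H$, that is, cyclic orderings of the edges in which the head of each edge is the tail of the next; parallel edges are distinguished. Suppose $H$ is regular, with $N$ vertices and adjacency matrix $\mathrm{Adj}(H)$. The BEST theorem and the matrix-tree theorem \cite[\S 5.6]{stanley} give
\begin{equation} \label{eq:best}
\ec(H)=((p-1)!)^N \cdot t(H),
\end{equation}
where $t(H)$ is the number of spanning trees directed towards a fixed vertex, and equals any principal $(N-1) \times (N-1)$ minor of $p \cdot \mathrm{Id}-\mathrm{Adj}(H)$.

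Regard a monomial as a graph, with an edge $i \to j$ for each factor $x_{i,j}$. Define a linear functional $\varphi$ on $\bZ[x_{i,j}]$ by sending a monomial to its number of Euler circuits if it is a regular graph on $\{1, \ldots, n\}$, and to zero otherwise. By \eqref{eq:best}, $\varphi(w_n)=((p-1)!)^n$ is prime to $p$. We show that the reduction of $\varphi$ vanishes on the stable ideal generated by $w_m$, for each $m<n$.

Substitute $\sum_{k,l} g_{i,k} h_{j,l} x_{k,l}$ for $x_{i,j}$ in $w_m$, and let $w_{b,c}$ be the coefficient of $\prod g_{i,k}^{b_{i,k}} \prod h_{j,l}^{c_{j,l}}$. Thus $w_{b,c}$ is the sum over all ways of relabeling the ends of the edges of $w_m$ so that $b_{i,k}$ of the tails at $i$ get label $k$, and $c_{j,l}$ of the heads at $j$ get label $l$. The ideal is spanned by the products $w_{b,c} \mu$ with $\mu$ a monomial. All monomials in such a product have the same in-degrees and out-degrees, so we may assume they are regular graphs on $\{1, \ldots, n\}$.

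Form a graph $H$ on the vertices $1, \ldots, n$, $1', \ldots, m'$, $1'', \ldots, m''$. It has the edges of $\mu$, an edge $i' \to j''$ for each edge $i \to j$ of $w_m$, a bundle of $b_{i,k}$ edges $k \to i'$, and a bundle of $c_{j,l}$ edges $j'' \to l$. This graph is regular. An Euler circuit of $H$ determines a relabeling as above and an Euler circuit of the resulting monomial, and is determined by these up to permuting the edges within each bundle. Hence
\begin{displaymath}
\ec(H)=\varphi(w_{b,c} \mu) \cdot \prod b_{i,k}! \prod c_{j,l}!.
\end{displaymath}
Let $\overline{H}$ be obtained by contracting each of these bundles that has exactly $p$ edges. Such a contraction preserves regularity and divides the number of Euler circuits by $p!$. So $\ec(\overline{H})$ is $\varphi(w_{b,c} \mu)$ times an integer prime to $p$.

The contractions identify each vertex $k$ with at most one $i'$ and at most one $j''$, and make no other identifications. Thus $\overline{H}$ has $N \ge n>m$ vertices. An edge of $\overline{H}$ starts at one of the $i'$ if and only if it comes from $w_m$, which holds if and only if it ends at one of the $j''$. After permuting rows and columns separately, $\mathrm{Adj}(\overline{H})$ is therefore block diagonal, with square blocks of sizes $m$ and $N-m$. Each block has row sums $p$, so the matrix has corank at least two modulo $p$. By \eqref{eq:best}, $p$ divides $\ec(\overline{H})$, and hence $\varphi(w_{b,c} \mu)$.

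This proves the first statement. We thus have a strictly ascending chain of $\GL \times \GL$-stable ideals, and these ideals are stable under the diagonal action of $\bG$.
\end{proof}

\end{document}
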